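# The price of log-concavity: sharp limits on posterior contraction for sparse vectors, low-rank matrices and images

Claude

*Autonomous unpublished manuscript*

**Abstract.** Can a log-concave prior give an optimal posterior for a sparse vector, a low-rank matrix or an image of bounded variation? We show that it cannot, and we determine the best contraction rate attainable by any log-concave prior. For $s$-sparse vectors in $\mathbb R^N$ the best squared radius is $\sqrt{Ns}$, against the minimax value $s\log(eN/s)$. For bounded planar images of bounded variation the best rate is $n^{-1/5}$, against $n^{-1/4}$. Posterior means are also polynomially suboptimal. The contraction lower bounds hold in non-conjugate models and for mixtures of exponentially many log-concave priors. The method builds on the prior mass ratio argument that Castillo introduced for Gaussian process priors.

## 1. The problem and previous work

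The lasso, nuclear norm penalization and wavelet soft thresholding are minimax up to logarithms, and each is the posterior mode for a log-concave prior. Such priors are attractive because, with a concave log-likelihood, the posterior can be sampled efficiently. Does *some* log-concave prior make the whole posterior, or at least its mean, optimal in these problems?

The best previous results we know are of three kinds.

**Failure of particular priors.** Castillo, Schmidt-Hieber and van der Vaart [9] showed that the i.i.d. Laplace prior with the lasso tuning has a suboptimal posterior. Bhattacharya, Dunson, Pati and Pillai [4] allowed a hyperprior on the scale. They excluded the radius $C\sqrt{\log N}$ for 1-sparse vectors and conjectured that the loss is polynomial.

**Failure of all Gaussian priors in white noise.** Agapiou and Wang [3] showed that Gaussian priors cannot beat linear estimators on Besov balls. Giordano, Ray and Schmidt-Hieber [13] proved the lower bound $n^{-(2+d)/(4+4d)}$ for generalized additive functions. They asked whether all Gaussian priors suffer a curse of dimensionality there, and conjectured that their bounds extend to random design and heteroscedastic noise. Both papers use the linearity of the posterior mean.

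**Success of Laplace priors at higher smoothness.** Log-concave priors can beat linear estimators. Besov–Laplace priors are minimax over $B^\alpha_{11}$ when $\alpha$ is large enough [1, 2, 3]. The low-regularity regime associated with total variation is left open in [3].

We know of no previous lower bound, beyond the minimax bound, that applies to all log-concave priors.

Castillo [7] proved lower bounds for a given Gaussian prior by showing that a small ball around the truth has far less prior mass than a larger neighbourhood. We use this idea to remove the data and the likelihood from the problem. We then show that every log-concave prior has a bad mass ratio at almost every sparse signal of a critical size.

## 2. Results

Let $H$ be a separable Hilbert space with closed balls $B(f,\varepsilon)$. A prior $\Pi$ is *log-concave* if $\Pi(tA+(1-t)A')\ge\Pi(A)^t\Pi(A')^{1-t}$ for all compact $A,A'$ and $0<t<1$. We assume no symmetry or independence, and priors may depend on $n$ and on the parameter class.

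We consider dominated models $(P_\theta)_{\theta\in H}$ with jointly measurable densities $p_\theta$ such that
$$\mathrm{KL}(P_f,P_\theta)\le \tfrac n2\|\theta-f\|^2\qquad\text{for all } f,\theta. \tag{KL}$$
The white noise model $Y=f+n^{-1/2}Z$ satisfies (KL). Up to a constant factor in $n$, so do:

- Gaussian regression with bounded design density and known noise variance bounded below;
- logistic regression with bounded design density;
- Gaussian linear regression with isotropic random design;
- white noise observations of a Lipschitz nonlinear forward map.

The *contraction radius* of $\Pi$ over a class $\mathcal F$ is
$$\varepsilon(\Pi,\mathcal F)=\inf\{\varepsilon\ge n^{-1/2}:\ E_f\,\Pi(B(f,\varepsilon)\mid Y)\ge\tfrac12\ \text{ for all }f\in\mathcal F\}.$$
Write $\bar\theta$ for the posterior mean. With infima over all log-concave priors, put
$$\mathrm{Post}(\mathcal F)=\inf_\Pi\varepsilon(\Pi,\mathcal F)^2,\qquad \mathrm{Mean}(\mathcal F)=\inf_\Pi\sup_{f\in\mathcal F}E_f\|\bar\theta-f\|^2 .$$

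For $d\ge2$, let $\mathrm{BV}_d\subset L^2[0,1]^d$ consist of the functions whose supremum norm and total variation are at most 1.

For $d\ge 1$, $1\le p<2$, $1\le q\le\infty$ and $\alpha':=\alpha-d(1/p-1/2)>0$, the Besov body $\mathcal B^\alpha_{pq}\subset\ell^2$ consists of the sequences $(f_j)_{j\ge0}$ with $f_j\in\mathbb R^{2^{jd}}$ and $\|(2^{j\alpha'}\|f_j\|_p)_j\|_{\ell^q}\le1$. Write $\psi_n(\gamma)=n^{-2\gamma/(2\gamma+d)}$.

**Theorem 1.** *In white noise, Mean and Post have the following orders. The constants depend only on $d,\alpha,p$, and $n$ is large in the last two rows.*

| Class | Minimax (known) | Mean | Post |
|---|---|---|---|
| $s$-sparse vectors in $\mathbb R^N$, $n=1$ | $s\log(eN/s)$ | $N^{1/3}s^{2/3}$ | $N^{1/2}s^{1/2}$ |
| $m\times m$ matrices of rank $\le s$, $n=1$ | $ms$ | $\gtrsim m^{4/3}s^{2/3}$ | $m^{3/2}s^{1/2}$ |
| $\mathrm{BV}_d$ | $n^{-1/d}$, up to logarithms | $n^{-3/(3d+1)}$ | $n^{-2/(2d+1)}$ |
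| $\mathcal B^\alpha_{pq}$ | $\psi_n(\alpha)$ | $\psi_n(\alpha\wedge3\alpha')$ | $\psi_n(\alpha\wedge2\alpha')$ |

*The entry marked $\gtrsim$ is a lower bound only. When $\alpha=3\alpha'$ for Mean, or $\alpha=2\alpha'$ for Post, the upper bound has an extra factor $\log n$.*

*The lower bounds for Post hold in every model satisfying (KL), in the following strong form. If $\delta^2$ is the table entry, then for every log-concave $\Pi$ there is an $f$ in the class with $E_f\Pi(B(f,\varepsilon)\mid Y)\le C\varepsilon/\delta$ for all $\varepsilon\ge n^{-1/2}$.*

See [10, 11] for the last two minimax rates. The last row shows that log-concave posteriors can be minimax when $\alpha>2d(1/p-1/2)$ and cannot when $\alpha<2d(1/p-1/2)$.

Theorem 1 follows from two general results. From now on we multiply the norm by $\sqrt n$, so that (KL) holds with $n=1$. Define the probability measure $\mu_f$ and the radius $\rho(f)$ by
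$$d\mu_f(\theta)\propto e^{-\|\theta-f\|^2/2}\,d\Pi(\theta),\qquad \rho(f)^2=\int\|\theta-f\|^2d\mu_f(\theta).$$

**Theorem 2.** *Let $\Pi$ be log-concave and $f\in H$.*

*(a) Under (KL), $E_f\Pi(B(f,\varepsilon)\mid Y)\le112\,\varepsilon/\rho(f)$ for all $\varepsilon\ge1$.*

*(b) In white noise, $E_f\int\|\theta-f\|^2d\Pi(\theta\mid Y)\le9\rho(f)^2$.*

Thus in white noise the contraction radius of every log-concave prior, at every truth, is of order $1\vee\rho(f)$. No tests or entropy conditions are needed.

Next let $E_{l,i}$, for $l\le k$ and $i\le b$, be mutually orthogonal $g$-dimensional subspaces of $H$. For $\beta\ge1$ put
$$\mathcal S=\Big\{\sum_{l=1}^ku_l:\ u_l\in\bigcup_{i\le b}E_{l,i},\ \|u_l\|\le2\beta\sqrt g\Big\},\qquad r^2=\beta^2kg .$$

**Theorem 3.** *There are universal positive constants $c_0,C_0,c,C$ for which the following hold.*

*(a) Let $\Pi$ be a mixture of $M$ log-concave priors and put $\kappa=4$, or a mixture of $M$ Gaussian priors and put $\kappa=2$. If $M(C_0\beta^\kappa/b)^{c_0k}<1$, there is $f\in\mathcal S$ such that, in every model satisfying (KL),*
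$$E_f\Pi(B(f,\varepsilon)\mid Y)\le C\varepsilon/r\qquad(\varepsilon\ge1).$$

*(b) If $\Pi$ is log-concave and $\beta^6\le b$, then in white noise $\sup_{f\in\mathcal S}E_f\|\bar\theta-f\|^2\ge cr^2$.*

**Corollary 4.** *The following hold in every model satisfying (KL), with $n=1$ in (i) and (ii).*

*(i) Over $s$-sparse vectors, every mixture of at most $e^{cs}$ log-concave priors has squared radius $\gtrsim\sqrt{Ns}$. If $N/s\ge C$, every mixture of at most $(N/s)^{cs}$ log-concave priors has squared radius $\gtrsim s(N/s)^{1/4}$.*

*(ii) For $s\le N/2$, the i.i.d. Laplace prior with any hyperprior on its scale has squared radius $\gtrsim\sqrt{Ns}$ over $s$-sparse vectors.*

*(iii) Let $\mathcal G$ be the class of functions $h(\sum_{i\le d}g_i(x_i))$ on $[0,1]^d$, where $h$ and the $g_i$ are 1-Lipschitz and bounded by 1. Over $\mathcal G$, every Gaussian prior has $L^2$ radius $\gtrsim n^{-1/(2+d)}$, and every log-concave prior has $L^2$ radius $\gtrsim n^{-2/(4+d)}$.*

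By (i), when $N/s$ is large a minimax prior needs $\exp(cs\log(N/s))$ log-concave components. Up to the constant $c$, this is the number of supports used by a spike-and-slab prior. Part (ii) proves the conjecture of [4]. Part (iii) answers the question of [13] and proves their random design conjecture for contraction rates. The minimax rate over $\mathcal G$ is $n^{-1/3}$, up to logarithms.

## 3. Prior mass ratios

The first lemma is a version of [7, Lemma 1], which goes back to Barron–Schervish–Wasserman and Ghosal–van der Vaart. A form with two concentric balls was used in [8].

**Lemma 5.** *Assume (KL). Let $\Pi$ be any prior, $\varepsilon\ge1$ and $\Delta>0$. If $\Pi(B(f,\varepsilon))\le e^{-\Delta}\Pi(B(f,2\varepsilon))$, then $E_f\Pi(B(f,\varepsilon)\mid Y)\le7\varepsilon^2/\Delta$.*

*Proof.* We may assume $\Pi(B(f,\varepsilon))>0$. Let $\nu$ be $\Pi$ conditioned on $B(f,2\varepsilon)$, and let $W=\int(\log(p_f/p_\theta))_+\,d\nu(\theta)$. Since $E_f(\log(p_\theta/p_f))_+\le1$, we have $E_fW\le2\varepsilon^2+1\le3\varepsilon^2$.

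On the event $W\le\Delta/2$, Jensen's inequality gives
$$\int (p_\theta/p_f)\,d\Pi\ge e^{-\Delta/2}\,\Pi(B(f,2\varepsilon)).$$
Also $E_f\int_{B(f,\varepsilon)}(p_\theta/p_f)\,d\Pi\le\Pi(B(f,\varepsilon))$. By Markov's inequality for $W$, the expected posterior mass is at most $6\varepsilon^2/\Delta+e^{-\Delta/2}\le7\varepsilon^2/\Delta$. ∎

**Lemma 6.** *Let $\Pi$ be log-concave, $\varepsilon\ge1$ and $\Pi(B(f,\varepsilon))>0$. With $\Delta=\log[\Pi(B(f,2\varepsilon))/\Pi(B(f,\varepsilon))]$,*
$$\rho(f)\le\max(4\varepsilon,\,16\Delta/\varepsilon).$$

*Proof.* The function $t\mapsto\log\Pi(B(f,t))$ is concave. Hence $\Pi(B(f,t))\le e^{t\Delta/\varepsilon}\,\Pi(B(f,\varepsilon))$ for $t\ge2\varepsilon$. The normalizing constant of $\mu_f$ is at least $e^{-\varepsilon^2/2}\Pi(B(f,\varepsilon))$.

Put $x_0=\max(2\varepsilon,8\Delta/\varepsilon)\ge2$. Using $e^{-a^2/2}=\int_a^\infty te^{-t^2/2}dt$, we get for $x\ge x_0$
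$$\mu_f(\|\theta-f\|>x)\le\int_x^\infty t\,e^{-t^2/2+t\Delta/\varepsilon+\varepsilon^2/2}dt\le\int_x^\infty te^{-t^2/4}dt=2e^{-x^2/4}.$$
Therefore $\rho(f)^2\le x_0^2+8\le4x_0^2$. ∎

Now let $\Pi$ be any mixture of log-concave priors $\Pi_\tau$ whose radii satisfy $\rho_\tau(f)\ge R$ for all $\tau$. Then, under (KL),
$$E_f\Pi(B(f,\varepsilon)\mid Y)\le112\,\varepsilon/R\qquad(\varepsilon\ge1).\tag{1}$$
This is trivial if $R\le4\varepsilon$. Otherwise Lemma 6 gives $\Pi_\tau(B(f,\varepsilon))\le e^{-\varepsilon R/16}\Pi_\tau(B(f,2\varepsilon))$ for every $\tau$. Integrating over $\tau$ and applying Lemma 5 gives (1). The case of one component is Theorem 2(a).

## 4. Random tilts

We use two standard facts.

First, log-concavity of finite measures is preserved by continuous linear maps, by multiplication with integrable continuous log-concave functions, and by weak limits [5].

Second, suppose a probability measure $\mu$ on $\mathbb R^g$ equals $e^{-a\|\theta\|^2/2}$ times a log-concave measure. The Brascamp–Lieb inequality [6], applied on the affine hull of the support, gives
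$$\operatorname{Var}_\mu F\le a^{-1}\int\|\nabla F\|^2d\mu.\tag{2}$$
We call $\mu$ *strongly log-concave* if it has this form with $a=1$. Its *tilt* by $y$ is the probability measure $d\mu^y\propto e^{\langle y,\theta\rangle}d\mu$.

The next lemma is the main estimate. Its proof uses an auxiliary Gaussian observation, the device behind Eldan's stochastic localization [12].

**Lemma 7.** *Let $\mu$ be strongly log-concave on $\mathbb R^g$, let $S(y)=\int\|\theta\|^2d\mu^y$, and let $Z$ be standard Gaussian. Then $\sqrt S$ is 1-Lipschitz, and for $\beta\ge1$*
$$E\,S(\beta Z)\le9\beta^4S(0).$$
*If $\mu$ is Gaussian, $\beta^4$ can be replaced by $\beta^2$.*

*Proof.* For $t\ge0$, let $S(y,t)$ be the mean of $\|\theta\|^2$ under the probability measure proportional to $e^{\langle y,\theta\rangle-t\|\theta\|^2/2}\mu$. Under this measure, (2) gives $\operatorname{Var}\|\theta\|^2\le4S(y,t)/(1+t)$.

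At $t=0$, for a unit vector $v$,
$$|\partial_vS|=|\operatorname{Cov}(\|\theta\|^2,\langle v,\theta\rangle)|\le2\sqrt S.$$
This proves the Lipschitz claim. Moreover $\partial_tS=-\frac12\operatorname{Var}\|\theta\|^2\ge-2S/(1+t)$, so
$$S(y,0)\le(1+t)^2S(y,t).$$

Take $t=\beta^2$. Let $\xi\sim\mu$ be independent of $Z$, and put $X=t\xi+\beta Z$. By Bayes' formula, $S(X,t)=E[\|\xi\|^2\mid X]$, so $E\,S(X,t)=S(0)$. The two bounds above give
$$\sqrt{S(\beta Z)}\le t\|\xi\|+(1+t)\sqrt{S(X,t)}.$$
Taking $L^2$ norms yields $E\,S(\beta Z)\le(1+2\beta^2)^2S(0)\le 9\beta^4S(0)$.

If $\mu=N(a,\Sigma)$, then $\Sigma\preceq I$ and $\mu^y=N(a+\Sigma y,\Sigma)$. Hence $E\,S(\beta Z)=S(0)+\beta^2\operatorname{tr}\Sigma^2\le2\beta^2S(0)$. ∎

**Lemma 8.** *Let $\Pi$ be log-concave, and let $\pi$ be the orthogonal projection onto a finite-dimensional subspace $E$.*

*(a) The image of $\mu_f$ under $\pi$ is strongly log-concave. Almost surely, so is the image of the white noise posterior. Adding $u\in E$ to $f$, respectively to $Y$, tilts the image by $u$.*

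*(b) $|\rho(f)-\rho(f')|\le2\|f-f'\|$ for all $f,f'\in H$.*

*Proof.* (a) The measure $\mu_f$ is proportional to $e^{-\|\pi(\theta-f)\|^2/2}$ times the finite log-concave measure $e^{-\|(I-\pi)(\theta-f)\|^2/2}\Pi$. This gives the claims for $\mu_f$.

The white noise likelihood is $e^{\langle\pi Y,\theta\rangle-\|\pi\theta\|^2/2}\Lambda(\theta)$. In an orthonormal basis of $E^\perp$, the factor $\Lambda$ is the limit of the martingale
$$\Lambda_j=\exp\sum_{i\le j}(Y_i\theta_i-\theta_i^2/2).$$
For each $\theta$ this martingale has mean one and is bounded in $L^2(P_0)$. It therefore converges almost everywhere and in $L^1(P_0\otimes\Pi)$. Along a subsequence, $\Lambda_j\Pi\to\Lambda\Pi$ in total variation for almost every $Y$. So $\Lambda\Pi$ is almost surely log-concave, under $P_0$ and under the equivalent law $P_f$. The claims for the posterior follow as before.

(b) In finite dimension, $\mu_{f'}=(\mu_f)^{f'-f}$. By Lemma 7, the root second moment about $f$ changes by at most $\|f-f'\|$ under this tilt. Moving the centre from $f$ to $f'$ costs at most the same amount. In general, project $\Pi,f,f'$ onto the first $j$ coordinates. The resulting radii converge by dominated convergence. ∎

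**Proof of Theorem 2(b).** Translate so that $f=0$. In finite dimension the posterior is $(\mu_0)^Z$, and Lemma 7 with $\beta=1$ gives the claim.

In general, apply this to the image of $\Pi$ on the first $j$ coordinates. As in Lemma 8, along a subsequence the likelihoods converge almost everywhere and their $\Pi$-integrals converge almost surely. The radii converge to $\rho(0)$. Fatou's lemma, first in $\theta$ and then in $Y$, finishes the proof. ∎

## 5. Proof of Theorem 3

Put $A=\beta^2g$, so that $r^2=kA$. Let $\pi_{l,i}$ be the projection onto $E_{l,i}$, and let $\pi_l=\sum_i\pi_{l,i}$.

For each $l$, independently, choose $i_l$ uniformly from $\{1,\dots,b\}$ and put $u_l=\beta U_l$. Here $U_l$ is a standard Gaussian vector in $E_{l,i_l}$, conditioned on $\sqrt g/2\le\|U_l\|\le2\sqrt g$. The probability of this event is positive for each $g$ and tends to 1 as $g\to\infty$, so it is at least a universal $p_0>0$. Note that $A/4\le\|u_l\|^2\le4A$.

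**Proposition 9.** *Let $\eta=10^{-4}$ and $f=\sum_lu_l$. For a log-concave prior with $\kappa=4$, or a Gaussian prior with $\kappa=2$,*
$$P\big(\rho(f)^2\le\eta r^2\big)\le(C_0\beta^\kappa/b)^{\eta k/2}.$$

*Proof.* For $h\in H$ put $e_l(h)=\int\|\pi_l(\theta-h)\|^2d\mu_h$. Then $\sum_le_l(h)\le\rho(h)^2$.

*Step 1: a new component is rarely recovered.* Fix $h$ with $\pi_lh=0$. By Lemmas 7 and 8(a),
$$E\int\|\pi_{l,i_l}\theta\|^2d\mu_{h+u_l}\le\frac{9\beta^\kappa}{p_0b}\sum_i\int\|\pi_{l,i}\theta\|^2d\mu_h=\frac{9\beta^\kappa}{p_0b}\,e_l(h).$$
If $e_l(h+u_l)\le A/16$, the triangle inequality in $L^2$ shows that the integral on the left is at least $(\sqrt A/2-\sqrt A/4)^2=A/16$. By Markov's inequality,
$$P\big(e_l(h+u_l)\le A/16\big)\le\frac{144\,\beta^\kappa}{p_0b}\cdot\frac{e_l(h)}A.\tag{3}$$

*Step 2: delete components at random.* Let $I\subset\{1,\dots,k\}$ contain each index independently with probability $\eta$, independently of $f$. Put $h=\sum_{l\notin I}u_l$. Let $V$ be the number of $l\in I$ such that
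$$e_l(h)\le136A\qquad\text{and}\qquad e_l(h+u_l)\le A/16.\tag{4}$$
Given $I$ and $h$, the events (4) for $l\in I$ are independent. By (3), each has probability at most $w:=136\cdot144\,\beta^\kappa/(p_0b)$. Hence
$$E\,t^V\le e^{wtk}\qquad(t\ge1).\tag{5}$$

*Step 3: a small radius forces $V$ to be large.* Fix $f$ with $\rho(f)^2\le\eta kA$, and let $E_I$ denote the average over $I$ only. Lemma 8(b) gives $\rho(h)^2\le2\rho(f)^2+32A|I|$, so
$$E_I\,\rho(h)^2\le34\,\eta kA.$$
The expected number of indices violating the first condition in (4) is therefore at most $34\eta k/136=\eta k/4$.

For the second condition, note that the law of $h+u_l$ given $l\in I$ equals the law of $h$ given $l\notin I$. So the expected number of $l\in I$ violating it is
$$\frac\eta{1-\eta}\,E_I\,\#\{l\notin I:e_l(h)>A/16\}\le\frac\eta{1-\eta}\cdot544\,\eta k\le\frac{\eta k}4.$$
Since $E_I|I|=\eta k$, we obtain $E_IV\ge\eta k/2$. By Jensen's inequality, $E_I\,t^V\ge t^{\eta k/2}$.

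Combining this with (5) gives $P(\rho(f)^2\le\eta r^2)\le e^{wtk}t^{-\eta k/2}$. If $w\le\eta/2$, the choice $t=\eta/(2w)$ yields the bound $(2ew/\eta)^{\eta k/2}$. If $w>\eta/2$, this bound is trivial. ∎

**Proof of Theorem 3(a).** Take $c_0=\eta/2$. By Proposition 9 and a union bound, some $f\in\mathcal S$ has radius greater than $\sqrt\eta\,r$ under all $M$ components. Apply (1). ∎

**Remark (hyperpriors on a scale).** Let $\Pi_\tau$ be the law of $\tau\xi$, where $\xi$ is log-concave. For $a\ge1$ we have $\rho_{a\tau}(af)\le a\rho_\tau(f)$, because reweighting by a decreasing function of $\|\theta-f\|$ lowers its second moment. Lemma 8(b) then gives
$$\rho_{a\tau}(f)\le a\rho_\tau(f)+4(a-1)r\qquad(f\in\mathcal S).$$
So if $\rho_\tau(f)>\sqrt\eta\,r$ on a geometric grid of ratio $1+\sqrt\eta/8$, then $\rho_\tau(f)\ge\sqrt\eta\,r/4$ between the grid points. Hence Theorem 3(a) covers any hyperprior on $\tau\in[\tau_0,\tau_1]$, with $M=C(1+\log(\tau_1/\tau_0))$.

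**Proof of Theorem 3(b).** Put $R_l(f)=E_f\|\pi_l(\bar\theta-f)\|^2$. This is finite by Theorem 2(b).

Fix $l$ and $h$ with $\pi_lh=0$, and let $Y=h+Z$. Let $a_i$ be the posterior mean of $\pi_{l,i}\theta$, and let $v_i$ be the trace of its posterior covariance. Then $R_l(h)=\sum_iE\|a_i\|^2$.

As a function of $\pi_{l,i}Y$, the vector $a_i$ has Jacobian equal to this covariance, which lies between $0$ and $I$. Gaussian integration by parts gives
$$Ev_i=E\langle\pi_{l,i}Z,a_i\rangle\le(g\,E\|a_i\|^2)^{1/2}.$$
Thus $b^{-1}\sum_iEv_i\le(gR_l(h)/b)^{1/2}$.

Let $a'$ be the posterior mean of $\pi_{l,i_l}\theta$ for the data $Y+u_l$. Apply Lemma 7 to the posterior marginal, centred at its mean. Since $\beta^6\le b$,
$$E\|a'-a_{i_l}\|^2\le\frac{9\beta^4}{p_0}\Big(\frac{gR_l(h)}b\Big)^{1/2}\le\frac9{p_0}\big(A\,R_l(h)\big)^{1/2}.$$
By the symmetry of $U_l$, we have $E\|a_{i_l}-u_l\|^2\ge E\|u_l\|^2\ge A/4$. Also $E\|a'-u_l\|^2\le E\,R_l(h+u_l)$. Therefore
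$$A/4\le2E\,R_l(h+u_l)+\frac{18}{p_0}\big(A\,R_l(h)\big)^{1/2},$$
and so $R_l(h)+E\,R_l(h+u_l)\ge cA$.

Finally take $f=\sum_l\delta_lu_l$, where the $\delta_l\in\{0,1\}$ are independent fair coins. Conditioning on all terms but the $l$th gives $E\,R_l(f)\ge cA/2$. Summing over $l$ proves the claim. ∎

## 6. Proof of Theorem 1

Put $\kappa=4$ for Post and $\kappa=6$ for Mean. We keep the norm multiplied by $\sqrt n$, so squared errors are divided by $n$ at the end.

### 6.1 Lower bounds

Let $c_*=\min(1,1/(eC_0))$. Suppose a class contains a set $\mathcal S$ with
$$1\le\beta^\kappa\le c_*b.\tag{6}$$
Then Theorem 3 gives a lower bound of order $r^2=\beta^2kg$. For Post, the bound holds in the strong form, and also for mixtures of at most $e^{c_0k/2}$ components.

*Sparse vectors.* If $N/s$ exceeds a large constant, take $g=1$, $k=s$, $b=\lfloor N/s\rfloor$ and $\beta^\kappa=c_*b$. Then $r^2\asymp s(N/s)^{2/\kappa}$. For larger $s$, pass to the subclass whose sparsity is a small constant multiple of $N$. If $N$ is bounded, the claim follows from $\varepsilon\ge1$ for Post, and from Theorem 3(b) with $k=b=\beta=1$ for Mean.

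*Low rank.* Let each $E_{l,i}$ consist of the matrices supported on one given row. Take $g=m$, $k=s$, $b=\lfloor m/s\rfloor$ and $\beta^\kappa=c_*b$. Then $r^2\asymp ms(m/s)^{2/\kappa}$. The case of bounded $m/s$ is handled as above.

*Bounded variation.* Divide $[0,1]^d$ into $L^d$ equal cubes, and let each $E_{l,i}$ be spanned by the indicator of one cube. Take $k=L^{d-1}$ and $b=L$. A sum of $k$ such indicators, with heights at most $1/(2d)$ in absolute value, lies in $\mathrm{BV}_d$. So we may take $\beta=\sqrt n\,L^{-d/2}/(4d)$. Condition (6) holds for $L=\lceil Cn^{\kappa/(\kappa d+2)}\rceil$ and large $n$. Then $r^2/n\asymp1/L\asymp n^{-\kappa/(\kappa d+2)}$.

*Besov bodies.* We use a single level $j$ and $g=1$, in two ways.

- Take $k=1$, $b=2^{jd}$ and $2\beta=\sqrt n\,2^{-j\alpha'}$, with $j$ minimal such that $\beta^\kappa\le c_*b$. This gives $r^2/n\asymp\psi_n(\kappa\alpha'/2)$.
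- Take $\beta=1$, $b=\lceil1/c_*\rceil$ and $k=\lfloor2^{jd}/b\rfloor$, with $j$ maximal such that $2^{j(2\alpha+d)}\le n/4$. Then $2k^{1/p}\le\sqrt n\,2^{-j\alpha'}$, so $\mathcal S$ lies in the class. This gives $r^2/n\asymp\psi_n(\alpha)$.

### 6.2 Upper bounds from Laplace priors

Define the *cost* of a prior at $f$ to be $\rho(f)^2$ if $\kappa=4$, and $E_f\|\bar\theta-f\|^2$ if $\kappa=6$. By Theorem 2(b) and Markov's inequality, it suffices to bound the cost. For product priors, costs add over coordinates. A point mass at zero costs $x^2$ at $x$.

**Lemma 10.** *For $\lambda\ge1$, the prior on $\mathbb R$ with density proportional to $e^{-\lambda|\theta|}$ has cost $\lesssim\lambda^{2-\kappa}+(x^2\wedge\lambda^2)$ at $x$. Its posterior mean satisfies $|\bar\theta(y)|\le C|y|/\lambda^2$ for $|y|\le\lambda/2$.*

*Proof.* Let $\omega(\theta)=e^{-\theta^2/2-\lambda|\theta|}$. Then $\int\omega\gtrsim1/\lambda$ and $\int\theta^2e^{\lambda|\theta|/2}\omega\lesssim\lambda^{-3}$. Hence $\rho(0)\lesssim1/\lambda$, and for $|y|\le\lambda/2$,
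$$|\bar\theta(y)|=\frac{|\int\theta\sinh(y\theta)\,\omega|}{\int\cosh(y\theta)\,\omega}\lesssim\frac{|y|}{\lambda^2}.$$

Lemma 8(b) gives $\rho(x)\le\rho(0)+2|x|$. Integration by parts gives $\rho(x)^2\le1+\lambda\rho(x)$, so $\rho(x)\le2\lambda$. This proves the case $\kappa=4$.

The function $\bar\theta$ is odd and 1-Lipschitz. So for $|y|>\lambda/2$ we have $|\bar\theta(y)|\le|y|\le4|y|^3/\lambda^2$, and therefore $E\,\bar\theta(Z)^2\lesssim\lambda^{-4}$. Integration by parts also gives $|\bar\theta(y)-y|\le\lambda$. Hence
$$|\bar\theta(x+Z)-x|\le\min\big(|\bar\theta(Z)|+2|x|,\ \lambda+|Z|\big),$$
which proves the case $\kappa=6$. ∎

*Sparse vectors.* The i.i.d. Laplace prior costs $\lesssim N\lambda^{2-\kappa}+s\lambda^2$. Take $\lambda^\kappa=N/s$.

For the function classes, consider $D$ coordinates whose $\ell^p$ norm is at most $R$. Put
$$T=D\,(R^p/D)^{(\kappa-2)/(\kappa-p)}.$$
Some log-concave product prior on these coordinates has cost
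$$\lesssim\min(D,\,T,\,R^2).\tag{7}$$
Indeed, $\lambda=1$ gives $D$, and the point mass gives $R^2$. If $T\le D$, then $R^p\le D$. In that case take $\lambda^{\kappa-p}=D/R^p$ and use $x^2\wedge\lambda^2\le|x|^p\lambda^{2-p}$.

*Besov bodies.* Apply (7) at each level, with $D_j=2^{jd}$ and $R_j=\sqrt n\,2^{-j\alpha'}$. Once $R_j^\kappa\le D_j$ we have $R_j^2\le T_j$, so we use point masses at all sufficiently high levels. As a function of $j$, $T_j$ is proportional to $2^{jp(2\alpha-\kappa\alpha')/(\kappa-p)}$.

- If $2\alpha<\kappa\alpha'$, then $\sum_j\min(D_j,T_j)$ consists of two geometric series that meet where $R_j^p\asymp D_j$. The sum is $\lesssim n\psi_n(\alpha)$.
- If $2\alpha>\kappa\alpha'$, then $\sum_j\min(T_j,R_j^2)$ consists of two geometric series that meet where $R_j^\kappa\asymp D_j$. The sum is $\lesssim n\psi_n(\kappa\alpha'/2)$.
- If $2\alpha=\kappa\alpha'$, the latter sum has $O(\log n)$ equal terms followed by a geometric tail.

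*Bounded variation.* Use the Haar basis. Let $f^{(j)}$ be obtained by averaging $f$ over the dyadic cubes of side $2^{-j}$. The Poincaré inequality on each cube gives $\|f-f^{(j)}\|_{L^1}\lesssim2^{-j}$. This has two consequences.

- The $D_j\asymp2^{jd}$ rescaled coefficients at level $j$ have $\ell^1$ norm at most $R_j=C\sqrt n\,2^{j(d/2-1)}$.
- Since $|f|\le1$, we have $\|f-f^{(J)}\|_{L^2}^2\lesssim2^{-J}$.

Use (7) with $p=1$ at the levels $j<J$, and point masses at the others. The constant coefficient costs $O(1)$. Since $d\ge2$, the $T_j$ increase geometrically, so the total cost is $\lesssim T_J+n2^{-J}$. For $2^J\asymp n^{\kappa/(\kappa d+2)}$, both terms have order $2^{J(d-1+2/\kappa)}\asymp n\cdot n^{-\kappa/(\kappa d+2)}$.

### 6.3 Upper bound for low rank

Let $\Pi$ have density proportional to $e^{-\lambda\|\theta\|_*}$, where $\|\theta\|_*=\sum_i\sigma_i(\theta)$ is the nuclear norm. The vector field $\theta\mapsto\theta\theta^{\mathsf T}\theta$ has divergence $(2m+1)\|\theta\|^2$. Integration by parts, followed by the inequalities of Hölder and Jensen, gives
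$$(2m+1)E_\Pi\|\theta\|^2=\lambda\,E_\Pi\sum_i\sigma_i^3\ge\lambda m^{-1/2}\big(E_\Pi\|\theta\|^2\big)^{3/2}.$$
So $E_\Pi\|\theta\|^2\le9m^3/\lambda^2$. Take $\lambda^2=m^{3/2}s^{-1/2}$ and $\varepsilon^2=18m^{3/2}s^{1/2}$. Then $\Pi(B(0,\varepsilon))\ge1/2$.

Let $f$ have rank at most $s$. We use the standard decomposability of the nuclear norm. For a matrix $x$, obtain $x^\perp$ by projecting on the left and right onto the orthogonal complements of the column and row spaces of $f$. Then $\|f+x^\perp\|_*=\|f\|_*+\|x^\perp\|_*$. The matrix $x-x^\perp$ has rank at most $2s$ and norm at most $\|x\|$. Hence
$$\|f\|_*+\|x\|_*-2\sqrt{2s}\,\|x\|\le\|f+x\|_*\le\|f\|_*+\|x\|_* .$$
Integrating over balls gives
$$\frac{\Pi(B(f,2\varepsilon))}{\Pi(B(f,\varepsilon))}\le e^{4\sqrt{2s}\,\lambda\varepsilon}\,\frac{\Pi(B(0,2\varepsilon))}{\Pi(B(0,\varepsilon))}\le2e^{4\sqrt{2s}\,\lambda\varepsilon}.$$
By Lemma 6, $\rho(f)^2\lesssim\varepsilon^2+s\lambda^2\lesssim m^{3/2}s^{1/2}$. This completes the proof of Theorem 1. ∎

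## 7. Proof of Corollary 4

(i) The first claim was shown in Section 6.1. For the second, take $g=1$, $k=s$, $b=\lfloor N/s\rfloor$ and $\beta^4=\sqrt b$. For large $b$ we have $(C_0\beta^4/b)^{c_0s}\le b^{-c_0s/4}$. So Theorem 3(a) applies, with $r^2=sb^{1/4}$.

(ii) Let $f$ have $s$ coordinates equal to $x=(N/s)^{1/4}$ and the others zero. Let $C_1$ be a large constant, and consider the Laplace prior with parameter $\lambda$.

- If $\lambda\ge C_1x$, Lemma 10 gives $\bar\theta(x)\le x/2$. Since $\bar\theta(x)$ is the mean of $\mu_x$, each nonzero coordinate contributes at least $x^2/4$ to $\rho(f)^2$.
- If $\lambda<C_1x$, the one-dimensional measure $\mu_0$ has density at most $C(1+\lambda)\lesssim x$. So each zero coordinate contributes $\gtrsim x^{-2}$.

Thus $\rho(f)^2\gtrsim\sqrt{Ns}$ for every $\lambda>0$. Apply (1).

(iii) We use ridge cosines, in the spirit of Barron's lower bound for linear approximation [14]. For $v\in\{1,\dots,L\}^d$, the functions $\cos(2\pi v\cdot x)$ are orthogonal. If $|t|\le1/(2\pi L)$, then $t\cos(2\pi v\cdot x)\in\mathcal G$: take $g_i(x_i)=v_ix_i/L$ and $h(u)=t\cos(2\pi Lu)$.

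So $\mathcal G$ contains a set $\mathcal S$ with $k=g=1$, $b=L^d$ and $\beta\asymp\sqrt n/L$. Condition (6) holds for $L=\lceil Cn^{\kappa/(2\kappa+2d)}\rceil$ and large $n$. Theorem 3(a) gives an $L^2$ radius $\gtrsim1/L$. Take $\kappa=2$ for Gaussian priors and $\kappa=4$ for log-concave priors. ∎

## References

1. S. Agapiou, M. Dashti, T. Helin. Rates of contraction of posterior distributions based on $p$-exponential priors. *Bernoulli* 27 (2021).
2. S. Agapiou, A. Savva. Adaptive inference over Besov spaces in the white noise model using $p$-exponential priors. *Bernoulli* 30 (2024).
3. S. Agapiou, S. Wang. Laplace priors and spatial inhomogeneity in Bayesian inverse problems. *Bernoulli* 30 (2024).
4. A. Bhattacharya, D. Dunson, D. Pati, N. Pillai. Sub-optimality of some continuous shrinkage priors. *Stochastic Process. Appl.* 126 (2016).
5. C. Borell. Convex measures on locally convex spaces. *Ark. Mat.* 12 (1974).
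6. H. Brascamp, E. Lieb. On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems. *J. Funct. Anal.* 22 (1976).
7. I. Castillo. Lower bounds for posterior rates with Gaussian process priors. *Electron. J. Stat.* 2 (2008).
8. I. Castillo, A. van der Vaart. Needles and straw in a haystack. *Ann. Statist.* 40 (2012).
9. I. Castillo, J. Schmidt-Hieber, A. van der Vaart. Bayesian linear regression with sparse priors. *Ann. Statist.* 43 (2015).
10. M. del Álamo, H. Li, A. Munk. Frame-constrained total variation regularization for white noise regression. *Ann. Statist.* 49 (2021).
11. D. Donoho, I. Johnstone. Minimax estimation via wavelet shrinkage. *Ann. Statist.* 26 (1998).
12. R. Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. *Geom. Funct. Anal.* 23 (2013).
13. M. Giordano, K. Ray, J. Schmidt-Hieber. On the inability of Gaussian process regression to optimally learn compositional functions. *NeurIPS* (2022).
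14. A. Barron. Universal approximation bounds for superpositions of a sigmoidal function. *IEEE Trans. Inform. Theory* 39 (1993).
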